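\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools,enumitem}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Threshold rigidity for the conformal Steklov eigenvalue]{Corrected boundary bubbles, threshold rigidity, and attainment for the first conformal Steklov eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}

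\begin{document}
\begin{abstract}
Let $(M^n,g)$, $n\ge2$, be a compact connected manifold with boundary. We prove that the supremum of the normalized first Steklov eigenvalue over the conformal class of $g$ is strictly larger than its value on the Euclidean ball, unless $M$ is conformally diffeomorphic to the ball. For $n=2$ this is the strict bound by $2\pi$ required in the existence theorem of Petrides. Consequently, every conformal class on a compact surface with boundary contains a smooth maximal metric. For $n\ge3$, we deduce that the supremum is attained by a generalized metric associated with a free boundary $n$-harmonic map into a Hilbert ball. The proof corrects a concentrating boundary bubble until the square of its constrained gradient is small compared with its reduced energy. The reduced coefficient is local or global according to the order of conformal flatness at the center, and we show that it is positive in each case.
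\end{abstract}
\keywords{Steklov eigenvalue, conformal class, boundary bubble, free boundary harmonic map}
\subjclass{58J50 (primary); 35P15, 53C18, 58E20 (secondary).}
\maketitle

\section{Introduction}
The conformal Steklov problem asks whether a conformal class on a manifold with boundary contains a metric with largest normalized first eigenvalue. Let $(M^n,g)$ be smooth, compact, and connected, with $n\ge2$ and $\partial M\ne\emptyset$. Orientability is not assumed. The first nonzero Steklov eigenvalue is
\[
\sigma_1(g)=\inf\left\{\int_M|du|_g^2\,dV_g:\ \int_{\partial M}u\,d\sigma_g=0,\quad\int_{\partial M}u^2\,d\sigma_g=1\right\}.
\]
The normalized eigenvalue and its conformal supremum are
\begin{equation}\label{eq:def}
\mathcal J(g)=\sigma_1(g)\,|\partial M|_g\,\Vol(M,g)^{(2-n)/n},
\qquad
\Sigma(M,[g])=\sup_{\widetilde g\in[g]}\mathcal J(\widetilde g).
\end{equation}
Let $B$ be the closed Euclidean unit ball and $\omega$ its volume. The supremum for $B$ is
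\[
S_\ast=n\,\omega^{2/n},
\]
which equals $2\pi$ when $n=2$. On any $M$, conformal metrics that concentrate at a boundary point and approximate $B$ have $\mathcal J$ tending to $S_\ast$. Such boundary bubbles are the obstruction to compactness of maximizing sequences. We determine the conformal classes in which the supremum exceeds their limiting value.

Weinstock found the sharp bound for the disc \cite{We}. Fraser and Schoen bounded $\mathcal J$ by the relative conformal volume, which gives $\Sigma(B)=S_\ast$ in all dimensions \cite{FS11}. They also related maximal metrics on surfaces to free boundary harmonic maps and minimal surfaces \cite{FS13,FS16}. Hassannezhad proved that $\Sigma(M,[g])$ is finite \cite{Ha}. Karpukhin and M\'etras showed that, for $n\ge3$, the normalization \eqref{eq:def} is the one associated with free boundary $n$-harmonic maps \cite{KM}.

For surfaces, Petrides proved that a smooth maximal metric exists provided $\Sigma(M,[g])>2\pi$ \cite[Theorem~2]{P19}. Whether this hypothesis holds in every conformal class on every surface other than the disc was left open; see the survey \cite{CGGS}. Matthiesen and Petrides treat the annulus and the M\"obius band \cite{MP}, and certain classes with many boundary components are covered by Karpukhin and Stern \cite{KS}. For the Laplacian on a closed manifold, the analogous strict inequality is a theorem of Petrides \cite{P14,P15}. We know of no corresponding rigidity theorem for \eqref{eq:def} when $n\ge3$.

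\begin{introthm}[Strict inequality and rigidity]\label{thm:main}
Assume $n\ge2$. If $(M,g)$ is not conformally diffeomorphic to the Euclidean ball, then
\[
\Sigma(M,[g])>S_\ast .
\]
\end{introthm}

Theorem~\ref{thm:main} is the combination of Propositions~\ref{prop:global}, \ref{prop:local}, and~\ref{prop:log}. By the inequality of \cite{FS11}, it also shows that the relative conformal volume of such a manifold exceeds $\omega$ by an amount independent of the target dimension. On surfaces it removes the hypothesis from the existence theorem.

\begin{introthm}[Maximal metrics on surfaces]\label{thm:surfaces}
Assume $n=2$. Every conformal class on $M$ contains a smooth metric attaining $\Sigma(M,[g])$. First eigenfunctions of this metric define a free boundary harmonic map $\Phi$ into a Euclidean unit ball, with $\int_M|d\Phi|^2=\Sigma(M,[g])$.
\end{introthm}

In higher dimensions we prove attainment in a generalized sense. For a probability measure $\mu$ on $\partial M$, put $\Var_\mu u=\int|u|^2d\mu-|\int u\,d\mu|^2$.

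\begin{introthm}[Threshold compactness and attainment]\label{thm:attain}
Assume $n\ge3$ and that $(M,g)$ is not conformally diffeomorphic to the ball. Put $\Lambda=\Sigma(M,[g])^{n/2}$. Let $\mu$ be a weak limit of the normalized boundary measures of a maximizing sequence for \eqref{eq:def}.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em]
\item The measure $\mu$ has no atoms, and restriction to the boundary extends to a bounded map $W^{1,n}(M,\ell^2)\to L^2(\mu,\ell^2)$.
\item There is $\Phi\in W^{1,n}(M,\ell^2)$ with $|\Phi|\le1$ in $M$, $|\Phi|=1$ on $\partial M$, and $\int_M|d\Phi|^n=\Lambda$, such that for all $u\in C^\infty(M)$
\begin{equation}\label{eq:EL}
\int_M|d\Phi|^{n-2}\langle d\Phi,du\rangle=\Lambda\int_{\partial M}\Phi u\,d\mu,
\qquad
\int_M|d\Phi|^{n-2}|du|^2\ge\Lambda\Var_\mu u .
\end{equation}
\end{enumerate}
Thus the generalized metric $|d\Phi|^2g$, with boundary measure $\mu$, has normalized first eigenvalue $\Sigma(M,[g])$.
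\end{introthm}

Theorems~\ref{thm:surfaces} and~\ref{thm:attain} are proved in Section~\ref{sec:attain}. For $n\ge3$ we do not assert further regularity of $\Phi$, or that its image has finite dimension.

Our starting point is the analysis of the Escobar functional by Mukherjee and Sarkar \cite{MS}. At a non-umbilic point, their standard bubble has constrained gradient of order $\eps$. Solving the complementary equation lowers it to order $\eps^2$ at suitable centers, and completing the square gives a reduced energy of order $\eps^2$ with a definite sign. We apply this separation of orders to maps. A bubble map $\varphi:M\to\R^n$ with $|\varphi|=1$ on $\partial M$ has an energy excess $\Delta$ and a constrained gradient norm $r$, and we prove
\[
\Sigma(M,[g])\ge(1-C_nr^2)\,n(\omega+\Delta)^{2/n}.
\]
For the standard bubble, the loss $r^2$ can be as large as the gain $\Delta$. After correction it is an arbitrarily small fraction of $\Delta$, provided the reduced coefficient is positive.

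Let $d$ be the order to which the conformal class is flat at the center. If $2d<n$, the excess has order $\eps^{2d}$, and if $2d=n$ it has order $\eps^n\log(1/\eps)$. In both cases the coefficient is a squared distance to the range of the conformal Killing operator. The use of this operator to correct a bubble is due to Brendle \cite{Br}, and to Brendle and Chen in the boundary case \cite{BC}. If $2d>n$, which includes all surfaces, the excess has order $\eps^n$ and its coefficient is a renormalized $n$-energy. Its sign comes from the area formula, so no positive mass theorem is needed. Perturbing a concentrating metric in order to control a multiple eigenvalue is also the strategy of \cite{P14,P15} on closed manifolds.

We first define the bubbles and prove the eigenvalue estimate. We then treat the global coefficient and the two local coefficients. The last section derives compactness and attainment.

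\section{Analytic and geometric preliminaries}\label{sec:prelim}
We abbreviate $\Sigma=\Sigma(M,[g])$. Constants denoted $C_n$ depend only on $n$. The half-space $\R^n_+=\{y_n\ge0\}$ is closed, $B_R^+=\{y\in\R^n_+:|y|<R\}$, and repeated indices are summed.

\subsection{Boundary densities and convexity}
For a boundary measure $\mu$, define $\sigma_1(g,\mu)$ by replacing $d\sigma_g$ with $d\mu$ in the definition of $\sigma_1(g)$.

\begin{lemma}[Independent boundary densities]\label{lem:density}
If $\widetilde g\in[g]$ and $\mu=\rho\,d\sigma_{\widetilde g}$ with $\rho$ positive and continuous, then
\[
\sigma_1(\widetilde g,\mu)\,\mu(\partial M)\Vol(M,\widetilde g)^{(2-n)/n}\le\Sigma .
\]
\end{lemma}
\begin{proof}
By uniform approximation and homogeneity in $\mu$, we may assume that $\rho$ is smooth and $\rho\ge1$. Choose uniformly bounded smooth functions $v_t\ge0$, supported in the collar of width $t$, with $e^{(n-1)v_t}=\rho$ on $\partial M$. The metric $e^{2v_t}\widetilde g$ has boundary measure $\mu$, and its Dirichlet form is at least that of $\widetilde g$. Its volume tends to $\Vol(M,\widetilde g)$ as $t\to0$.
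\end{proof}

\begin{lemma}[Finite minimax principle]\label{lem:minimax}
Let $\mathcal K\subset\R^m$ be nonempty and convex. If $\inf_{t\in\mathcal K}\alpha\cdot t\le0$ for every probability vector $\alpha$, then $\inf_{t\in\mathcal K}\max_jt_j\le0$.
\end{lemma}
\begin{proof}
Otherwise $\mathcal K$ is disjoint from $(-\infty,c)^m$ for some $c>0$. A normalized separating functional is a probability vector $\alpha$ with $\alpha\cdot t\ge c$ on $\mathcal K$.
\end{proof}

\subsection{Coordinates at a boundary point}
Fix any $p\in\partial M$. In a boundary chart $x\in\R^n_+$ centered at $p$, write $g=(\det g)^{1/n}\exp k(x)$, with $k$ symmetric and trace-free. A linear change of coordinates gives $k(0)=0$. Hence one of the following alternatives holds.
\begin{enumerate}[leftmargin=3em]
\item[(G)] There is a boundary chart with $k=O(|x|^d)$ for an integer $d>n/2$.
\item[(L)] The largest integer $d$ for which some boundary chart has $k=O(|x|^d)$ satisfies $1\le d\le n/2$.
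\end{enumerate}
Fix such a chart and such an integer $d$. When $n=2$ we use isothermal coordinates, so that $k=0$ and (G) holds. After a dilation, the chart contains $\{|x|\le1\}$.

Put $N=M\setminus\{p\}$ and $y=x/|x|^2$. We call $\{|y|\ge1\}$ the end of $N$ and write $N_R=N\setminus\{|y|>R\}$. Fix a metric $\gamma$ on $N$, conformal to $g$, which equals $|x|^{-4}\exp k(x)$ on the end. In the coordinates $y$,
\begin{equation}\label{eq:end}
\gamma=\exp h,\qquad\tr h=0,\qquad|\partial^jh|\le C_j|y|^{-d-j},\qquad h=H+O(|y|^{-d-1}).
\end{equation}
Here $h$ is the conjugate of $k$ by the reflection $I-2x\otimes x/|x|^2$. The tensor $H$ is homogeneous of degree $-d$ and corresponds to the degree-$d$ Taylor term of $k$. Choose a smooth $\chi\ge0$ that vanishes near $[0,1]$ and equals one on $[2,\infty)$. Define $Y:N\to\R^n_+$ by $Y=\chi(|y|)y$ on the end and $Y=0$ elsewhere. Finally, put
\[
\mathcal D=\{\psi\in C_c^\infty(N,\R^n):\psi_n=0\text{ on }\partial N\}.
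\]
Compact supports are allowed to meet $\partial N$.

\subsection{Boundary bubbles}
The Cayley map and its conformal factor are
\[
\mathcal C(z)=\frac{2(z+e_n)}{|z+e_n|^2}-e_n,\qquad\lambda(z)=\frac2{|z+e_n|^2},\qquad\mathcal C^*\delta=\lambda^2\delta .
\]
It sends $\R^n_+$ onto $B\setminus\{-e_n\}$, with $\mathcal C(0)=e_n$. On $\{z_n=0\}$ we have $|\mathcal C|=1$ and $\partial_n\mathcal C=-\lambda\mathcal C$.

\begin{definition}[Bubble families]\label{def:bubble}
Bubble data consist of a map $Z\in Y+\mathcal D$ and, for small $\eps>0$, metrics $\gamma_\eps$ on $N$ and continuous functions $\rho_\eps$ on $\partial N$ such that:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2em]
\item $\gamma_\eps=\gamma$ near $p$, and $\gamma_\eps$ is conformal to the pullback of $\gamma$ by a diffeomorphism of $N$ equal to the identity near $p$; moreover, $\rho_\eps\to1$ at $p$;
\item $K^{-1}\gamma\le\gamma_\eps\le K\gamma$ and $K^{-1}\le\rho_\eps\le K$, with $K$ independent of $\eps$;
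\item for every $c>0$, $\gamma_\eps\to\delta$ and $\rho_\eps\to1$ uniformly on $\{\eps|y|\ge c\}$.
\end{enumerate}
The associated map, metric, and boundary measure are
\[
\varphi_\eps=\mathcal C(\eps Z),\qquad g_\eps=\eps^2\lambda(\eps Z)^2\gamma_\eps,\qquad\mu_\eps=\rho_\eps\,d\sigma_{g_\eps}.
\]
\end{definition}

Since $Z_n$ is bounded below, $\eps Z_n\ge-1/2$ for small $\eps$. Near $p$, the map $\varphi_\eps$ is a M\"obius transformation of $x$ and $g_\eps=4\eps^2|x+\eps e_n|^{-4}\exp k$. Thus both are smooth on $M$, and $g_\eps$ is isometric to a metric in $[g]$. Also $|\varphi_\eps|=1$ on $\partial M$, and $|d\varphi_\eps|_{g_\eps}=|dZ|_{\gamma_\eps}$ is uniformly bounded. Put
\[
\|u\|_\eps^2=\int_M|du|^2\,dV_{g_\eps}+\int_{\partial M}u^2\,d\mu_\eps .
\]
Fix $R_0\ge2$ with $Z=y$ on $\{|y|\ge R_0\}$. Through $\varphi_\eps$, we identify this set, together with $p$, with $B_\eps=B\setminus\mathcal C(B^+_{\eps R_0})$. Let $q=2(n-1)/(n-2)$ if $n\ge3$, and $q=4$ if $n=2$.

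\begin{lemma}[Uniform Sobolev estimates]\label{lem:sobolev}
For small $\eps$, the restriction to $B_\eps$ of any $u\in H^1(M)$ has an extension $\widetilde u\in H^1(B)$ with
\begin{equation}\label{eq:sobolev}
\|\widetilde u\|_{H^1(B)}+\|u\|_{L^q(M,g_\eps)}+\|u\|_{L^q(\mu_\eps)}\le C\|u\|_\eps ,
\end{equation}
where $C$ depends only on $\gamma$, $R_0$, and $K$. If $\eps\to0$ and $\|u_\eps\|_\eps\le1$, then along a subsequence $\widetilde u_\eps\rightharpoonup u$ in $H^1(B)$ and
\[
\int_B|du|^2\le\liminf\int_M|du_\eps|^2\,dV_{g_\eps}.
\]
The $\mu_\eps$-integrals of $u_\eps^2$, $u_\eps$, and $u_\eps\varphi_\eps$ converge to the corresponding integrals on $\partial B$. Finally, for small $\eps$,
\begin{equation}\label{eq:universal}
\int_Mu^2|d\varphi_\eps|^2\,dV_{g_\eps}\le C_n\|u\|_\eps^2 .
\end{equation}
\end{lemma}
\begin{proof}
Subtract the mean of $u$ on the half-annulus $\{R_0\le|y|\le2R_0\}$, extend from there to $B^+_{R_0}$, and add the mean back. The resulting bound on the Dirichlet integral is scale invariant. The Poincar\'e inequality on $B$, with the boundary $L^2$ norm on a fixed hemisphere, then bounds $\widetilde u$.

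On the fixed connected domain $N_{2R_0}$, the metric $g_\eps$ is uniformly equivalent to $\eps^2\gamma$. The Sobolev, trace, and Poincar\'e inequalities give a constant $c$ such that the interior and boundary $L^q$ norms of $u-c$ on this domain are at most $C\eps^{(n-1)/q+1-n/2}\|u\|_\eps$. The exponent is nonnegative. The half-annulus, where $u=\widetilde u$, carries a fixed fraction of both the volume and the boundary measure of $N_{2R_0}$. It therefore controls the two $L^q$ norms of $c$, which proves \eqref{eq:sobolev}.

Since $q>2$, sets of small measure contribute uniformly little to the integrals of $u_\eps^2$. The convergence statements follow from (c) and the compact embeddings on $B$. The same argument shows that the left side of \eqref{eq:universal}, evaluated at $u_\eps$, tends to $n\int_Bu^2$. This is at most a dimensional constant, because $\int_B|du|^2+\int_{\partial B}u^2\le1$. Hence \eqref{eq:universal} follows by contradiction.
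\end{proof}

\section{Coercivity and the eigenvalue estimate}\label{sec:coercivity}
For a bubble family, write $\varphi_i$ for the components of $\varphi_\eps$ and define
\begin{gather*}
Q_\eps(u,v)=\int_M\langle du,dv\rangle\,dV_{g_\eps}-\int_{\partial M}uv\,d\mu_\eps,
\qquad
r_\eps=\max_i\sup_{\|u\|_\eps\le1}Q_\eps(\varphi_i,u),\\
E_\eps=\int_M|d\varphi_\eps|^2\,dV_{g_\eps},
\qquad
\Delta_\eps=\frac12E_\eps-\frac{n-2}2\Vol(M,g_\eps)-\omega .
\end{gather*}
Thus $r_\eps$ measures the gradient of the energy under the constraint $|\varphi|=1$ on $\partial M$, with multiplier $\mu_\eps$. By Definition~\ref{def:bubble}, $\Delta_\eps\to0$, and
\begin{equation}\label{eq:excess}
\Delta_\eps=\eps^n\int_N\lambda(\eps Z)^n\Bigl(\frac12|dZ|^2-\frac{n-2}2\Bigr)dV_{\gamma_\eps}-\eps^n\int_{\R^n_+}\lambda(\eps y)^n\,dy .
\end{equation}

\subsection{Completing the square}

\begin{proposition}[Eigenvalue estimate near a bubble]\label{prop:criterion}
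If $r_\eps\to0$, then for small $\eps$
\begin{equation}\label{eq:criterion}
\Sigma\ge(1-C_nr_\eps^2)\,n(\omega+\Delta_\eps)^{2/n}.
\end{equation}
In particular, there is $\eta_n>0$, depending only on $n$, such that $\Sigma>S_\ast$ whenever some bubble family satisfies
\begin{equation}\label{eq:goal}
\Delta_\eps>0,\qquad r_\eps^2\le\eta_n\Delta_\eps\qquad\text{for all small }\eps .
\end{equation}
\end{proposition}
\begin{proof}
\emph{Correction of the density.} We seek a symmetric matrix $S$ with
\[
\int_{\partial M}\langle S\varphi_\eps,\varphi_\eps\rangle\varphi_i\varphi_j\,d\mu_\eps=Q_\eps(\varphi_i,\varphi_j)\qquad(1\le i,j\le n).
\]
The linear map of $S$ on the left converges to $S\mapsto\bigl(\int_{\partial B}\langle S\theta,\theta\rangle\theta_i\theta_j\,d\theta\bigr)$. This map is invertible, since its pairing with $S\ne0$ is $\int_{\partial B}\langle S\theta,\theta\rangle^2>0$. The norms $\|\varphi_i\|_\eps$ converge to a dimensional constant. Hence $S$ exists and $|S|\le C_nr_\eps$.

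Put $\mu'=(1+\langle S\varphi_\eps,\varphi_\eps\rangle)\mu_\eps$, which has positive density, and let $Q'$ be the corresponding form. Then
\begin{equation}\label{eq:Qprime}
Q'(\varphi_i,\varphi_j)=0,\qquad|Q'(\varphi_i,u)|\le C_nr_\eps\|u\|_\eps,\qquad\mu'(\partial M)=E_\eps .
\end{equation}
The last identity is the trace of the first, because $|\varphi_\eps|=1$ on $\partial M$.

\smallskip\noindent\emph{The complementary gap.} For small $\eps$, every $v$ orthogonal to $1,\varphi_1,\dots,\varphi_n$ in $L^2(\mu')$ satisfies
\begin{equation}\label{eq:gap}
Q'(v,v)\ge\tfrac14\|v\|_\eps^2 .
\end{equation}
Otherwise normalize $\|v_\eps\|_\eps=1$ and apply Lemma~\ref{lem:sobolev}. The limit $v$ has $\int_B|dv|^2\le5/8$ and $\int_{\partial B}v^2\ge3/8$, and its trace is orthogonal to the spherical harmonics of degrees zero and one. This is impossible, since the next Steklov eigenvalue of $B$ is $2$.

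\smallskip\noindent\emph{The lower bound.} Let $\bar\varphi$ be $\varphi_\eps$ minus its $\mu'$-average. Subtracting an average decreases the $L^2$ norm, so $Q'(a\cdot\bar\varphi,a\cdot\bar\varphi)\ge0$ for $a\in\R^n$. If $\int u\,d\mu'=0$, write $u=a\cdot\bar\varphi+v$ with $v$ as in \eqref{eq:gap}. Then $|a|^2\le C_n\int u^2d\mu'$, and
\[
Q'(u,u)\ge\tfrac14\|v\|_\eps^2-C_nr_\eps|a|\|v\|_\eps\ge-C_nr_\eps^2\int_{\partial M}u^2\,d\mu' .
\]
Thus $\sigma_1(g_\eps,\mu')\ge1-C_nr_\eps^2$. The arithmetic--geometric mean inequality gives
\[
E_\eps=(n-2)\Vol(M,g_\eps)+2(\omega+\Delta_\eps)\ge n\Vol(M,g_\eps)^{(n-2)/n}(\omega+\Delta_\eps)^{2/n}.
\]
Lemma~\ref{lem:density} and \eqref{eq:Qprime} now prove \eqref{eq:criterion}. The last assertion follows because $\Delta_\eps\to0$.
\end{proof}

\subsection{The gradient in inverted coordinates}
For $\xi\in C_c^\infty(N,\R^n)$, put
\[
\mathscr R_\eps(\xi)=\int_N\langle dZ_a,d\xi_a\rangle\,dV_{\gamma_\eps}+\int_{\partial N}\xi_n\rho_\eps\,d\sigma_{\gamma_\eps}.
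\]
Let $\|\mathscr R_\eps\|$ be its dual norm with respect to $\|(1+\eps|Z|)\,d\xi\|_{L^2(N,\gamma_\eps)}$.

\begin{lemma}[Estimate for the constrained gradient]\label{lem:residual}
Assume $d\ge n/2$. Suppose that $A_{ab}=\langle dZ_a,dZ_b\rangle_{\gamma_\eps}-\delta_{ab}$ satisfies $|A|\le C|y|^{-d}$ on the end, uniformly in $\eps$. Then
\[
r_\eps\le C_n\eps^{n/2}\|\mathscr R_\eps\|+O(\eps^{n/2}),
\]
and the remainder is $o(\eps^{n/2})$ if $d>n/2$.
\end{lemma}
\begin{proof}
Fix $i$ and put $w=\lambda^{n-2}\nabla\mathcal C_i$. Since $\mathcal C_i$ is harmonic for $\lambda^2\delta$, we have $\Div w=0$. On $\{z_n=0\}$ we have $w_n=-\lambda^{n-1}\mathcal C_i$, and on $\{z_n\ge-1/2\}$
\[
(1+|z|)|w|\le C_n\lambda^{n/2-1},\qquad(1+|z|)|\partial w|\le C_n\lambda^{n-1}\le C_n\lambda^{n/2}.
\]
For $u\in C^\infty(M)$ set $\xi=u\,w(\eps Z)$. The product rule gives the exact identity
\begin{equation}\label{eq:identity}
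Q_\eps(\varphi_i,u)=\eps^{n-1}\mathscr R_\eps(\xi)-\eps^n\int_Nu\,(\partial_bw_a)(\eps Z)A_{ab}\,dV_{\gamma_\eps}.
\end{equation}
Here $\xi=O(|y|^{2-2n})$ and $d\xi=O(|y|^{1-2n})$ at infinity, so a cutoff argument shows that the bound defining $\|\mathscr R_\eps\|$ applies to $\xi$. By \eqref{eq:universal},
\[
\eps^{n-2}\|(1+\eps|Z|)d\xi\|_2^2\le C_n\int_M\bigl(|du|^2+u^2|d\varphi_\eps|^2\bigr)dV_{g_\eps}\le C_n\|u\|_\eps^2 .
\]
This bounds the first term of \eqref{eq:identity} as claimed.

Let $q'<2$ be the conjugate exponent of $q$. Choose $d_0\in[n/2,d]$ with $d_0q'<n$, taking $d_0>n/2$ if $d>n/2$. By H\"older's inequality and \eqref{eq:sobolev}, the second term is at most
\[
C\|u\|_\eps\Bigl(\eps^n+\eps^{d_0q'}\int_{\R^n_+}\lambda^{n-q'}|z|^{-d_0q'}dz\Bigr)^{1/q'}\le C\eps^{d_0}\|u\|_\eps .
\]
The integral converges at infinity because $d_0\ge1$ and $q'<n$.
\end{proof}

\section{The global reduced coefficient}\label{sec:global}
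Throughout this section assume (G). The tensor $h$ is then square integrable on the end, and the leading coefficient is a minimum over maps defined on all of $N$. Norms and integrals refer to $\gamma$ unless another metric is indicated.

\subsection{The renormalized energy}
Let $\mathcal H$ be the completion of $\mathcal D$ in the norm $\|d\psi\|_2$. For $n\ge3$ it embeds in $L^{2n/(n-2)}(N)$. For $n=2$ it is $(H^1(M)/\R)\times H_0^1(M)$. If $n\ge3$, let $\mathcal F$ be the convex set of smooth positive functions on $N$ equal to one outside a compact set. If $n=2$, put $\mathcal F=\{1\}$ and omit the terms with coefficient $n-2$ below. For $f\in\mathcal F$ and $Z\in Y+\mathcal D$, define
\[
\mathscr L(f,Z)=\lim_{R\to\infty}\left[\int_{N_R}\Bigl(\frac f2|dZ|^2-\frac{n-2}2f^{n/(n-2)}\Bigr)-|B_R^+|\right].
\]
The limit exists because $\det\gamma=1$ and $|dy|^2=n+O(|h|^2)$ on the end. For $\psi\in\mathcal D$,
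\[
\mathscr L(f,Y+\psi)=\mathscr L(f,Y)+\int_Nf\langle dY,d\psi\rangle+\frac12\int_Nf|d\psi|^2 .
\]
The linear term is bounded on $\mathcal H$. Indeed, if $\psi$ is supported far out in the end, it equals $\int(\gamma^{ab}-\delta^{ab})\partial_b\psi_a\,dy$, since $\int\Div\psi\,dy=0$. For $n\ge3$, a cutoff and the Sobolev inequality give the general case. For $n=2$, integration by parts represents the term by smooth compactly supported interior and boundary densities. These annihilate constants in the first component, because $y_1$ has zero flux through large half-circles.

Thus $\mathscr L(f,\cdot)$ extends to a continuous, convex, and coercive function on $Y+\mathcal H$. The reduced coefficient is
\[
\mathfrak m(f)=\min_{Z\in Y+\mathcal H}\mathscr L(f,Z).
\]
Put $\mathscr E(Z)=\sup_{f\in\mathcal F}\mathscr L(f,Z)$. Maximizing pointwise in $f$, and then truncating and smoothing the maximizer, gives
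\begin{equation}\label{eq:E}
\mathscr E(Z)=\mathscr L(1,Z)+\int_NG(|dZ|),\qquad G(t)=n^{-n/2}t^n-\frac{t^2}2+\frac{n-2}2\ge0 .
\end{equation}
For $n=2$ this holds with $G=0$. Write $|J_Z|$ for the product of the singular values of $dZ$.

\begin{lemma}[Area inequality]\label{lem:area}
For every $Z\in Y+\mathcal H$,
\[
\mathscr E(Z)\ge\int_N\bigl(n^{-n/2}|dZ|^n-|J_Z|\bigr)\ge0 .
\]
\end{lemma}
\begin{proof}
The integrand is nonnegative by the arithmetic--geometric mean inequality. If $Z\in Y+\mathcal D$, then
\[
\mathscr E(Z)=\lim_{R\to\infty}\Bigl[\int_{N_R}n^{-n/2}|dZ|^n-|B_R^+|\Bigr].
\]
For large $R$, the image of $\partial N_R$ avoids the interior of $B_R^+$, and interior points near $Re_n$ have exactly one preimage. The degree modulo two is therefore one throughout that interior. The area formula gives $\int_{N_R}|J_Z|\ge|B_R^+|$, which proves the assertion for such $Z$. For $n=2$, the general case follows by continuity and Fatou's lemma.

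Let $n\ge3$ and $Z=Y+\psi$ with $\mathscr E(Z)<\infty$. Since $G(t)\ge ct^n$ for large $t$, we have $d\psi\in L^2\cap L^n$. The averages of $\psi$ over $\{R<|y|<2R\}$ tend to zero, because $\psi\in L^{2n/(n-2)}$. By H\"older's and Poincar\'e's inequalities, the $L^2$ and $L^n$ norms of $\psi/R$ on these sets tend to zero. Cutting off and smoothing thus gives $\psi_j\in\mathcal D$ with $d\psi_j\to d\psi$ in $L^2\cap L^n$. The bound
\[
G(t)\le C\bigl(|t-\sqrt n|^2+|t-\sqrt n|^n\bigr)
\]
implies $\mathscr E(Y+\psi_j)\to\mathscr E(Z)$, and Fatou's lemma applies again.
\end{proof}

\subsection{The sign of the coefficient}

\begin{lemma}[Rigidity at zero energy]\label{lem:rigid}
If $\mathscr E(Z)\le0$ for some $Z\in Y+\mathcal H$, then $(M,g)$ is conformally diffeomorphic to $B$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:area}, the map $Z$ minimizes $\mathscr E$, and the singular values of $dZ$ coincide almost everywhere.

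\smallskip\noindent\emph{Surfaces.} Here $Z$ is harmonic, with $\partial_\nu Z_1=0$ and $Z_2=0$ on $\partial N$. The map $Y$ satisfies the same conditions near $p$, so $\psi=Z-Y$ is smooth on $M$. The maximum principle and the Hopf lemma show that $Z_2>0$ in the interior and $dZ\ne0$ on $\partial N$. Near $p$,
\[
\frac Z{|Z|^2}=\frac{x+|x|^2\psi}{1+2x\cdot\psi+|x|^2|\psi|^2}.
\]
Hence $\mathcal C\circ Z:M\to B$ is smooth, maps interior to interior and boundary to boundary, and is a local diffeomorphism along $\partial M$. Being harmonic and weakly conformal, it is locally holomorphic or antiholomorphic. It is therefore a branched covering. The only preimage of $-e_2$ is $p$, so it is a diffeomorphism.

\smallskip\noindent\emph{The conformal factor for $n\ge3$.} By \eqref{eq:E}, $Z$ locally minimizes the $n$-energy. It is therefore $C^{1,\alpha}_{\rm loc}$ in the interior \cite{Uh,To}, and smooth on the open interior set $U$ where $dZ\ne0$. We have $dZ-dY\in L^n(N)$. Thus $|dZ|^n$ is integrable away from $p$ and is not integrable near $p$; in particular, $U\ne\emptyset$.

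On $U$ write $Z^*\delta=s^{-2}g$, where $s=\sqrt n/|dZ|_g$. Let $P$ be the Schouten tensor of $g$ and put $\tau=|\nabla s|^2/(2s)$. Vanishing of the Schouten tensor of $s^{-2}g$ gives the first of the equations
\begin{equation}\label{eq:tractor}
\nabla^2s+sP=\tau g,\qquad d\tau=-P(\nabla s,\cdot).
\end{equation}
The second follows by differentiating $\tau$. This is the usual prolongation of the conformal Einstein equation \cite{BEG}. It is a linear first-order system for $(s,\nabla s,\tau)$ whose coefficients are smooth on $M$. Consequently, $s$ is bounded on every geodesic segment of finite length contained in $U$.

If $U$ had a boundary point in the interior of $M$, we could join a nearby point of $U$ to a closest zero of $dZ$ by such a segment. Along it $s\to\infty$, a contradiction. Hence $U$ is the whole interior. Solving \eqref{eq:tractor} along the normal geodesics of a collar extends $s$ and $\tau$ smoothly to $M$. At a zero of $s$, the identity $|\nabla s|^2=2s\tau$ shows that $s$ vanishes at least quadratically, so $s^{-n}$ is not integrable nearby. It follows that $s$ vanishes exactly at $p$.

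\smallskip\noindent\emph{The diffeomorphism for $n\ge3$.} The metric $s^{-2}g$ is smooth, flat, and complete on $N$. The forms $dZ_a$ are parallel for it, so $Z$ is a smooth local isometry up to $\partial N$. A component of $\partial N$ is complete and hence is mapped isometrically onto $\{y_n=0\}$. Along an inward normal geodesic from this component, $|Z_n|$ equals the arclength. Such geodesics never return to $\partial N$ and exist for all time. They define a right inverse of $Z$ on a closed half-space, whose image is open and closed in $N$. After a reflection if necessary, $Z$ is therefore an isometry onto $\R^n_+$.

The flat metric $(\mathcal C\circ Z)^*\delta=\widehat s^{-2}g$ has finite volume. The preceding argument, applied to $\widehat s$, shows that $\widehat s$ is smooth and positive on $M$. Thus $\mathcal C\circ Z$ extends to an isometry of $(M,\widehat s^{-2}g)$ onto $B$.
\end{proof}

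\begin{proposition}[Strict inequality in the global case]\label{prop:global}
Assume \textup{(G)} and that $(M,g)$ is not conformally diffeomorphic to $B$. Then $\mathfrak m(f)>0$ for some $f\in\mathcal F$, and $\Sigma>S_\ast$.
\end{proposition}
\begin{proof}
\emph{Positivity.} Suppose that $\mathfrak m\le0$ on $\mathcal F$. Given $f_1,\dots,f_m\in\mathcal F$, consider the convex set of $t\in\R^m$ for which some $Z$ satisfies $\mathscr L(f_j,Z)\le t_j$ for all $j$. Concavity in $f$ gives
\[
\sum_j\alpha_j\mathscr L(f_j,Z)\le\mathscr L\Bigl(\sum_j\alpha_jf_j,Z\Bigr)
\]
for probability vectors $\alpha$, so Lemma~\ref{lem:minimax} applies. The weakly compact sets $\{Z:\mathscr L(f,Z)\le c\}$, with $f\in\mathcal F$ and $c>0$, therefore have the finite intersection property. A common point has $\mathscr E(Z)\le0$, contrary to Lemma~\ref{lem:rigid}.

\smallskip\noindent\emph{The corrected bubble.} Fix $f$ with $\mathfrak m(f)>0$. Put $\gamma_f=f^{2/(n-2)}\gamma$, or $\gamma_f=\gamma$ if $n=2$, and let $Z^\ast$ minimize $\mathscr L(f,\cdot)$. Its components are $\gamma_f$-harmonic. The first $n-1$ have zero Neumann data, and $Z^\ast_n$ vanishes on $\partial N$.

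The function $Z_n^\ast-Y_n$ and its gradient tend to zero at infinity. For $n\ge3$, this follows from its $L^{2n/(n-2)}$ integrability, \eqref{eq:end}, and elliptic estimates on balls and half-balls of unit size. For $n=2$, the function is smooth on $M$ and vanishes at $p$. Since $Y_n\ge0$, the maximum principle gives $Z_n^\ast>0$ in the interior. Its inward $\gamma_f$-normal derivative $\rho$ is positive by the Hopf lemma and tends to one at infinity.

For any $Z\in Y+\mathcal D$, the choices $\gamma_\eps=\gamma_f$ and $\rho_\eps=\rho$ now give bubble data. Green's formula yields
\[
\mathscr R_\eps(\xi)=\int_N\langle d(Z-Z^\ast),d\xi\rangle_{\gamma_f}\,dV_{\gamma_f}.
\]
By Lemma~\ref{lem:residual}, and by dominated convergence in \eqref{eq:excess},
\[
r_\eps\le\eps^{n/2}\bigl(C_n\|d(Z-Z^\ast)\|_{L^2(\gamma_f)}+o(1)\bigr),
\qquad
(2\eps)^{-n}\Delta_\eps\to\mathscr L(f,Z)\ge\mathfrak m(f).
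\]
Choose $Z$ sufficiently close to $Z^\ast$ and then let $\eps\to0$. This gives \eqref{eq:goal}.
\end{proof}

\begin{remark}[The exact coefficient on an orientable surface]
Orient $N$ by $dy_1\wedge dy_2$. The form $\alpha=dZ^\ast_2-*dZ^\ast_1$ is smooth on $M$, closed, and coclosed, and its tangential boundary component vanishes. The signed area identity on $Y+\mathcal D$ and density give $\mathfrak m(1)=\frac12\|\alpha\|_2^2$. For another form $\beta$ with these properties, Stokes' theorem gives
\[
\int_M\langle\alpha,\beta\rangle=\lim_{R\to\infty}\int_{|y|=R}(y_2\,{*\beta}-y_1\beta)=-\pi\beta_p(\partial_{x_2}).
\]
Hence $\mathfrak m(1)=\frac{\pi^2}2\sum_j\beta_{j,p}(\partial_{x_2})^2$, where $(\beta_j)$ is an $L^2$-orthonormal basis of the space of such forms.
\end{remark}

\section{The local reduced coefficients}\label{sec:local}
Throughout this section assume (L), so that $n\ge3$ and $1\le d\le n/2$. The correction is now a diffeomorphism, and the coefficient depends only on $H$. Write
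\[
\mathsf LV=\partial V+(\partial V)^{\mathsf T}-\frac2n(\Div V)I
\]
for the conformal Killing operator. We regard $h$, $H$, and $\mathsf LV$ as fields of endomorphisms. With this convention, $\mathsf L$ commutes with M\"obius changes of coordinates. A vector field is called tangent if its normal component vanishes on the boundary of the half-space or ball.

\subsection{The leading term of the metric}
Put $\mathbb A=\{y\in\R^n_+:1<|y|<2\}$.

\begin{lemma}[Nontriviality of the leading term]\label{lem:jet}
The tensor $H$ is not a limit in $L^2(\mathbb A)$ of tensors $\mathsf LV$ with $V\in H^1(\mathbb A)$ and $V_n=0$ on $\{y_n=0\}$.
\end{lemma}
\begin{proof}
We use two standard facts, valid for $n\ge3$; see \cite{Da}. First,
\[
\|V\|_{H^1(\mathbb A)}\le C\bigl(\|\mathsf LV\|_2+\|V\|_2\bigr).
\]
Second, each third derivative of $V$ is a constant-coefficient combination of second derivatives of $\mathsf LV$.

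By the first fact, $\mathsf L$ has closed range on the tangent fields. If the lemma fails, then $H=\mathsf LV$ on $\mathbb A$ for a tangent field $V$. In the coordinates $x$, this reads $k_d=\mathsf LV$, where $k_d$ is the degree-$d$ Taylor term of $k$. By the second fact, $V$ is a polynomial in $x$. Its homogeneous part $V'$ of degree $d+1$ is tangent and satisfies $\mathsf LV'=k_d$. Pulling back by $x\mapsto x-V'(x)$ gives a boundary chart with $k=O(|x|^{d+1})$. This contradicts the maximality of $d$.
\end{proof}

Let $V_\eps$ be a smooth tangent field and $b_\eps$ a smooth boundary function, both compactly supported in $\{|y|>4\}$. Assume, uniformly in $\eps$, that
\begin{equation}\label{eq:small}
|y|^{-1}|V_\eps|+|\partial V_\eps|+|b_\eps|\le\min\{1/10,\,C|y|^{-d}\}.
\end{equation}
Then $\Theta_\eps=\mathrm{id}-V_\eps$ defines a diffeomorphism of $N$. We obtain bubble data by putting
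\[
Z=Y,\qquad\gamma_\eps=(\det d\Theta_\eps)^{-2/n}\Theta_\eps^*\gamma,\qquad
\rho_\eps\,d\sigma_{\gamma_\eps}=(1+b_\eps)\,dy'\quad\text{on }\{|y|\ge2\},
\]
with a fixed positive extension of $\rho_\eps$ to the rest of $\partial N$. Here $R_0=2$, and $K$ is independent of $V_\eps$ and $b_\eps$. Since $2d\ge d+1$, on the end we have
\begin{equation}\label{eq:heps}
\gamma_\eps=\exp h_\eps,\qquad\tr h_\eps=0,\qquad h_\eps=H-\mathsf LV_\eps+O(|y|^{-d-1}).
\end{equation}
Equation~\eqref{eq:excess} becomes
\begin{equation}\label{eq:excess-local}
\Delta_\eps=\eps^n\int_{|y|\ge2}\lambda(\eps y)^n\Bigl(\frac14|h_\eps|^2+O(|h_\eps|^3)\Bigr)dy+O(\eps^n).
\end{equation}

\subsection{The convergent coefficient}

\begin{proposition}[Strict inequality for $2d<n$]\label{prop:local}
If \textup{(L)} holds with $2d<n$, then $\Sigma>S_\ast$.
\end{proposition}
\begin{proof}
Transfer $H(z)$ to $B$ by $\mathcal C$. It belongs to $L^2(B)$ because $2d<n$. Let $T$ be its projection onto the orthogonal complement of $\{\mathsf LV:V\in H^1(B)\text{ tangent}\}$. By Lemma~\ref{lem:jet}, $T\ne0$.

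Since $T$ is symmetric and trace-free, the functional $\xi\mapsto\int_BT:\partial\xi$ vanishes on tangent fields in $H^1(B,\R^n)$. These fields form the common kernel of the functionals $\xi\mapsto\int_{\partial B}b\,\xi\cdot\nu$, where $\nu$ is the outward normal and $b$ is smooth and vanishes near $\pm e_n$. The first functional is therefore a norm limit of the latter ones. Also, smooth tangent fields vanishing near $\pm e_n$ are dense among tangent $H^1$ fields, since points have zero capacity. Given $\eta>0$, we can thus choose a smooth tangent $V$ and a smooth $b$, both vanishing near $\pm e_n$, with
\begin{equation}\label{eq:approx}
\left|\int_B(H-\mathsf LV):\partial\xi+\int_{\partial B}b\,\xi\cdot\nu\right|\le\eta\|\xi\|_{H^1(B)}.
\end{equation}

Express $V$ and $b$ in the coordinates $z$, and set
\[
V_\eps(y)=\eps^{d-1}V(\eps y),\qquad b_\eps(y)=\eps^db(\eps y).
\]
Condition \eqref{eq:small} holds for small $\eps$. Regard $h_\eps$ as a tensor on $B_\eps$. By \eqref{eq:heps}, $\eps^{-d}h_\eps\to H-\mathsf LV$ pointwise, with the square-integrable majorant $C|z|^{-d}$. Hence
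\begin{equation}\label{eq:coefficient}
\eps^{-2d}\Delta_\eps\longrightarrow\tfrac14\|H-\mathsf LV\|_{L^2(B)}^2\ge\tfrac14\|T\|_{L^2(B)}^2 .
\end{equation}

Let $\xi\in H^1(M,\R^n)$ satisfy $\|\xi\|_\eps\le1$. Subtract the identity $\int_B\Div\widetilde\xi-\int_{\partial B}\widetilde\xi\cdot\nu=0$ from $Q_\eps(\varphi_i,\xi_i)$. This gives
\[
Q_\eps(\varphi_i,\xi_i)=\int_{B_\eps}(e^{-h_\eps}-I):\partial\widetilde\xi-\eps^d\int_{\partial B}b\,\widetilde\xi\cdot\nu+O(\eps^{n/2}).
\]
The remainder consists of the integrals over $N_2$, $B\setminus B_\eps$, and their portions of the boundary. These sets have volume $O(\eps^n)$ and boundary measure $O(\eps^{n-1})$, so the bound follows from \eqref{eq:sobolev} and $(n-1)/q'=n/2$.

By \eqref{eq:approx}, $\limsup\eps^{-d}r_\eps\le C\eta$, where $C$ comes from \eqref{eq:sobolev} and is independent of $V$ and $b$. For sufficiently small $\eta$, this and \eqref{eq:coefficient} give \eqref{eq:goal}.
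\end{proof}

\subsection{The logarithmic coefficient}

\begin{proposition}[Strict inequality for $2d=n$]\label{prop:log}
If \textup{(L)} holds with $2d=n$, then $\Sigma>S_\ast$.
\end{proposition}
\begin{proof}
\emph{The periodic problem.} Call a vector field on $\R^n_+\setminus\{0\}$ periodic if $V(2y)=2^{1-d}V(y)$. For tensors and boundary functions use the factor $2^{-d}$. Equip these spaces with their norms on $\mathbb A$. The tensor $H$ is periodic. By Lemma~\ref{lem:jet}, it has a nonzero projection $T$ onto the orthogonal complement of the tensors $\mathsf LV$ with $V$ periodic and tangent.

The argument leading to \eqref{eq:approx} gives, for every $\eta>0$, a smooth periodic tangent field $V$ and a smooth periodic function $b$ such that
\begin{equation}\label{eq:periodic}
\left|-\int_{\mathbb A}(H-\mathsf LV):\partial\xi+\int_{\mathbb A\cap\{y_n=0\}}b\,\xi_n\right|\le\eta\|\xi\|_{H^1(\mathbb A)}
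\end{equation}
for all periodic $\xi$. If instead $\xi$ is supported in $\{2^{j-1}<|y|<2^{j+1}\}$, apply \eqref{eq:periodic} to $\sum_{l\in\mathbb Z}2^{l(d-1)}\xi(2^ly)$. Since $2d=n$, a change of variables and Poincar\'e's inequality give
\begin{equation}\label{eq:dyadic}
\left|-\int_{\R^n_+}(H-\mathsf LV):\partial\xi+\int_{\partial\R^n_+}b\,\xi_n\right|\le C_n\eta\|\partial\xi\|_2 .
\end{equation}

\smallskip\noindent\emph{The excess.} Take a cutoff $\zeta_\eps$ equal to one on $\{R\le|y|\le1/\eps\}$ and supported in $\{R/2\le|y|\le2/\eps\}$, with $|\partial\zeta_\eps|\le C/|y|$. Put $V_\eps=\zeta_\eps V$ and $b_\eps=\zeta_\eps b$. Fix $R$, depending on $V$ and $b$, so large that \eqref{eq:small} holds. The tensor $H-\mathsf LV$ has the same $L^2$ norm on each dyadic half-annulus. Equations \eqref{eq:heps} and \eqref{eq:excess-local} therefore yield
\begin{equation}\label{eq:log}
(2\eps)^{-n}\Delta_\eps=\tfrac14\|H-\mathsf LV\|_{L^2(\mathbb A)}^2\log_2\frac1\eps+O(1)
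\ge\tfrac14\|T\|_{L^2(\mathbb A)}^2\log_2\frac1\eps+O(1).
\end{equation}
In this proof the $O$-terms may depend on $V$ and $b$, whereas constants denoted $C$ do not.

\smallskip\noindent\emph{The gradient.} For $\xi$ supported in $\{|y|>2\}$, the divergence theorem gives
\[
\mathscr R_\eps(\xi)=\int_{\R^n_+}(e^{-h_\eps}-I):\partial\xi+\int_{\partial\R^n_+}b_\eps\xi_n .
\]
Use a dyadic partition of unity to split a general $\xi\in C_c^\infty(N,\R^n)$ into a part supported in $N_8$ and parts $\xi^j$, $j\ge3$, supported as in \eqref{eq:dyadic}. The first part contributes $O(1)\|d\xi\|_2$. Hardy's inequalities on the end, with the weights $1$ and $|y|^2$, give
\[
\sum_j(1+2^j\eps)^2\|\partial\xi^j\|_2^2\le C\|(1+\eps|Y|)d\xi\|_2^2 .
\]
For every $j$, Cauchy--Schwarz and the scaled trace inequality give $|\mathscr R_\eps(\xi^j)|\le O(1)\|\partial\xi^j\|_2$. If $2R\le2^j\le1/(2\eps)$, then \eqref{eq:heps} and \eqref{eq:dyadic} improve the coefficient to $C\eta+O(2^{-j})$. Summing by Cauchy--Schwarz, we obtain
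\[
\|\mathscr R_\eps\|\le C\eta\sqrt{\log(1/\eps)}+O(1).
\]
Lemma~\ref{lem:residual} now gives $r_\eps^2\le(C\eta^2+o(1))\eps^n\log(1/\eps)$. Together with \eqref{eq:log}, this proves \eqref{eq:goal} for small $\eta$.
\end{proof}

The three cases exhaust the alternatives (G) and (L). The proof of Theorem~\ref{thm:main} is complete.

\section{Compactness and attainment}\label{sec:attain}

\subsection{Surfaces}
\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
On the disc the Euclidean metric is maximal \cite{We}. Otherwise $\Sigma>2\pi$ by Theorem~\ref{thm:main}. For the first eigenvalue, \cite[Theorem~2]{P19} states that this inequality implies the existence of a smooth maximizing metric in $[g]$. By \cite{FS13}, such a metric has first eigenfunctions $u_1,\dots,u_m$ with $\sum u_i^2=1$ on $\partial M$. The map $\Phi=(u_1,\dots,u_m)$ is harmonic and satisfies $\partial_\nu\Phi=\sigma_1\Phi$. Its energy is $\sigma_1|\partial M|=\Sigma$.
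\end{proof}

\subsection{The dual problem in higher dimensions}
From now on assume $n\ge3$. Eigenvalue optimization over measures goes back to Kokarev \cite{Ko}. For maximizers on closed manifolds of higher dimension and Hilbert-valued eigenmaps, see \cite{P22,Vi}. Let $\sigma$ be the normalized boundary measure of $g$. For a probability measure $\nu$ on $\partial M$, put
\[
\mathcal V(\nu)=\sup\{\Var_\nu\Phi:\ \Phi\in C^\infty(M,\R^m),\ m\ge1,\ \|d\Phi\|_n\le1\}.
\]
Passing from $\Phi$ and $\Psi$ to $(\sqrt t\,\Phi,\sqrt{1-t}\,\Psi)$ takes the corresponding convex combinations of $|\Phi|^2$, $|d\Phi|^2$, and the variance. This justifies each use of convexity below.

\begin{lemma}[Compactness of the trace]\label{lem:trace}
Suppose that $\nu$ is not a Dirac mass and $\mathcal V(\nu)<\infty$. For every $\eta>0$,
\begin{equation}\label{eq:trace}
\|\Phi\|_{L^2(\nu)}^2\le\eta\|d\Phi\|_n^2+C_\eta\|\Phi\|_n^2 ,
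\end{equation}
with $C_\eta$ independent of the target dimension. Thus the trace extends to $W^{1,n}(M,\ell^2)$, and $\nu$ has no atoms. After composition with linear isometries, every bounded sequence in $W^{1,n}(M,\ell^2)$ has a subsequence converging weakly in that space and strongly in $L^2(\nu+\sigma)$.
\end{lemma}
\begin{proof}
The convex set $\{|d\Phi|^2:\Var_\nu\Phi=1\}\subset L^{n/2}(M)$ avoids the open ball of radius $1/\mathcal V(\nu)$. Separation gives $f\ge0$ with $\|f\|_{n/(n-2)}\le1$ and
\[
\Var_\nu\Phi\le\mathcal V(\nu)\int_Mf|d\Phi|^2 .
\]
Choose smooth $\chi_1,\chi_2:\partial M\to[0,1]$ with sum one, each vanishing on a set of $\nu$-measure at least $c>0$. Extend them, with values in $[0,1]$, to functions supported in a thin collar $\mathcal N$. Then
\[
c\|\chi_i\Phi\|_{L^2(\nu)}^2\le\Var_\nu(\chi_i\Phi)\le2\mathcal V(\nu)\|f\|_{L^{n/(n-2)}(\mathcal N)}\|d\Phi\|_n^2+C_{\mathcal N}\|\Phi\|_n^2 .
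\]
Shrinking the collar proves \eqref{eq:trace}. Atoms are excluded because points have zero $n$-capacity.

Let $(v_l)_{l\ge1}$ be an orthonormal basis of Neumann eigenfunctions of $M$. For each member $\Phi_j$ of a bounded sequence, apply Gram--Schmidt to the vectors $\int_M\Phi_jv_l$. This gives an isometry after which the $l$th vector lies in $\R^l\subset\ell^2$. Along a subsequence, each coefficient converges. The $H^1$ bound makes the tails uniformly small in $L^2(M)$, so the sequence converges there. It is bounded in $L^{2n}(M)$ and hence converges in $L^n(M)$. Now apply \eqref{eq:trace} for $\nu$ and for $\sigma$.
\end{proof}

In particular, $\mathcal V(\nu)$ is attained in $W^{1,n}(M,\ell^2)$. Poincar\'e's inequality and \eqref{eq:trace} also give $\|\Phi\|_{W^{1,n}}\le C\|d\Phi\|_n$ whenever $\int\Phi\,d\nu=0$.

\begin{lemma}[Duality]\label{lem:dual}
If $\nu$ is not a Dirac mass, then $\mathcal V(\nu)\ge1/\Sigma$.
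\end{lemma}
\begin{proof}
First let $\nu$ have a smooth positive density. For smooth $f>0$, apply Lemma~\ref{lem:density} to $f^{2/(n-2)}g$. It gives a smooth $u$ with $\Var_\nu u=1$ and $\int f|du|^2\le\Sigma\|f\|_{n/(n-2)}$. Choose smooth positive functions $f_1=1,f_2,\dots$, dense among the nonnegative continuous functions. Lemma~\ref{lem:minimax} and the triangle inequality give maps $\Phi_m$ with $\nu$-average zero and
\[
\Var_\nu\Phi_m=1,\qquad\int_Mf_j|d\Phi_m|^2\le\Sigma\|f_j\|_{n/(n-2)}+\frac1m\quad(j\le m).
\]
They are bounded in $H^1(M,\ell^2)$. After isometries as above, a subsequence converges weakly in $H^1$ and strongly in $L^2(M)$. By the usual trace interpolation inequality, it also converges in $L^2(\nu)$. The limit has variance one and satisfies $\int f_j|d\Phi|^2\le\Sigma\|f_j\|_{n/(n-2)}$ for all $j$. Hence $\|d\Phi\|_n^2\le\Sigma$, as required.

For general $\nu$ we may assume $\mathcal V(\nu)<\infty$. Compose the flows of finitely many vector fields tangent to $\partial M$ and spanning $T\partial M$. This gives diffeomorphisms $\theta_a$ of $M$ such that $\theta_0=\mathrm{id}$ and, for every $x\in\partial M$, the map $a\mapsto\theta_a(x)$ is a submersion to $\partial M$ near $a=0$. With a smooth probability density $\kappa_t$ supported in $\{|a|\le t\}$, the measure
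\[
\nu_t=(1-t)\int(\theta_a)_*\nu\,\kappa_t(a)\,da+t\sigma
\]
has a smooth positive density. Since $\|\Phi\circ\theta_a-\Phi\|_n\le C|a|\|d\Phi\|_n$, estimate \eqref{eq:trace} shows that $\int|\Phi|^2d\nu_t\to\int|\Phi|^2d\nu$ uniformly on bounded subsets of $W^{1,n}(M,\ell^2)$. Applying this to maps with $\nu$-average zero gives $1/\Sigma\le\limsup_{t\to0}\mathcal V(\nu_t)\le\mathcal V(\nu)$.
\end{proof}

\subsection{Maximizing sequences}

\begin{proof}[Proof of Theorem~\ref{thm:attain}]
Let $(g_j)$ be the maximizing sequence, with normalized boundary measures $\mu_j\rightharpoonup\mu$. H\"older's inequality and conformal invariance of the $n$-energy give
\begin{equation}\label{eq:holder}
\mathcal J(g_j)\Var_{\mu_j}\Phi\le\|d\Phi\|_n^2
\end{equation}
for smooth $\Phi$. Hence $\mathcal V(\mu)\le1/\Sigma$.

\smallskip\noindent\emph{Exclusion of concentration.} Suppose that $\mu=\delta_p$, and construct $Y$ at this point. The smooth map $F=\mathcal C\circ Y:M\to B$ sends $\partial M$ to $\partial B$ and has $F^{-1}(-e_n)=\{p\}$. It is a diffeomorphism near $p$ and is conformal at $p$. For large $j$, the measure $F_*\mu_j$ has no atom of mass at least $1/2$. Hersch's centering argument \cite{He} therefore gives M\"obius automorphisms $T_j$ of $B$ with $\int T_j\circ F\,d\mu_j=0$.

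Since $F_*\mu_j\rightharpoonup\delta_{-e_n}$, we must have $T_j^{-1}(0)\to-e_n$. Thus $dT_j\to0$ locally uniformly away from $-e_n$, and
\[
\Var_{\mu_j}(T_j\circ F)=1,\qquad\int_M|d(T_j\circ F)|^n\longrightarrow n^{n/2}\omega .
\]
Then \eqref{eq:holder} gives $\Sigma\le S_\ast$, contrary to Theorem~\ref{thm:main}. Therefore $\mu$ is not a Dirac mass. Lemma~\ref{lem:trace} proves (i), and Lemma~\ref{lem:dual} gives $\mathcal V(\mu)=1/\Sigma$.

\smallskip\noindent\emph{Variation of the measure.} Put
\[
\mathcal M=\Bigl\{\Phi\in W^{1,n}(M,\ell^2):\ \|d\Phi\|_n^2\le\Sigma,\ \int\Phi\,d\mu=0,\ \int|\Phi|^2d\mu=1\Bigr\}.
\]
By Lemma~\ref{lem:trace}, the set $\{|\Phi|^2:\Phi\in\mathcal M\}$ is nonempty, convex, and compact in $L^1(\mu+\sigma)$. Let $\nu$ be a probability measure with bounded density with respect to $\mu+\sigma$. For $0<t<1$, apply Lemmas~\ref{lem:trace} and~\ref{lem:dual} to $(1-t)\mu+t\nu$. They give $\Phi_t$ with $\mu$-average zero, $\|d\Phi_t\|_n^2\le\Sigma$, and
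\[
(1-t)\int|\Phi_t|^2d\mu+t\int|\Phi_t|^2d\nu\ge1 .
\]
The first integral is at most one, so the second is at least one. The second integral is bounded, so the first tends to one as $t\to0$. A limit $\Phi$ therefore belongs to $\mathcal M$ and satisfies $\int|\Phi|^2d\nu\ge1$.

By Lemma~\ref{lem:minimax} and compactness, one $\Phi\in\mathcal M$ satisfies this inequality for all such $\nu$. Hence $|\Phi|\ge1$ almost everywhere for $\mu+\sigma$, with equality $\mu$-almost everywhere.

\smallskip\noindent\emph{Variation of the map.} The map $\Phi$ minimizes $\|d\Psi\|_n^2/\Var_\mu\Psi$, and $\|d\Phi\|_n^2=\Sigma$. Composition with the nearest-point projection onto the unit ball leaves its $\mu$-trace unchanged. It strictly decreases the energy unless $d\Phi=0$ almost everywhere on $\{|\Phi|>1\}$. Thus $(|\Phi|-1)_+$ is constant, and its $\mu$-trace shows that the constant is zero. This proves $|\Phi|\le1$ in $M$ and $|\Phi|=1$ on $\partial M$.

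The first variation of the quotient gives the equation in \eqref{eq:EL}. Differentiating the quotient of $(\Phi,\sqrt t\,u)$ at $t=0^+$ gives the inequality. The metric $|d\Phi|^2g$ therefore has volume $\Lambda$ and first eigenvalue $\Lambda$ with respect to $\mu$. Its normalized first eigenvalue is $\Lambda^{2/n}=\Sigma$.
\end{proof}

\end{document}
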